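\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\title{The Navier--Stokes equations with $\dot B^1_{\infty,\infty}$ vortex filament initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the 3D Navier--Stokes equations with initial vorticity concentrated on a curve and with arbitrarily large circulation. We obtain local well-posedness for every closed well-stretched curve in the closure of $C^2$ in $\dot B^1_{\infty,\infty}$, and global well-posedness for infinite curves that are close to a line in $\dot B^1_{\infty,\infty}$. A small $BMO^{-1}$ field may be added to the initial velocity. Uniqueness holds in a scale-invariant neighbourhood of the heat flow of the filament. The results allow small corners, as well as nowhere differentiable curves of infinite length. To our knowledge, all earlier results for large circulation require a smooth curve.
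\end{abstract}

\section{Introduction and main results}

In many three dimensional flows the vorticity gathers in thin tubes, as in smoke rings and in the wake of a wing. The usual idealization of such a tube is a vortex filament. We study the evolution of a filament under the Navier--Stokes equations
\begin{equation}\label{NS}
\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \dv u=0\qquad\text{in }\R^3.
\end{equation}
Let $X(s)$ be a simple curve with image $\Gamma$. The filament with circulation $\alpha\in\R$ is the initial vorticity
\begin{equation}\label{vort}
\langle\curl u_0,\phi\rangle=\alpha\int\phi(X(s))\cdot dX(s),\qquad \phi\in C_c^\infty(\R^3;\R^3).
\end{equation}
The scaling $u\mapsto\lambda u(\lambda x,\lambda^2t)$ replaces $X$ by $\lambda^{-1}X(\lambda s)$ and does not change the Reynolds number $|\alpha|$. Thus $\dot H^{3/2}$, $\dot W^{1,\infty}$ and the larger space $\dot B^1_{\infty,\infty}$ are critical for the curve. Near $\Gamma$ the velocity has size $|\alpha|/\dist(x,\Gamma)$. It is not locally square integrable, so Leray's theory does not apply. For large $\alpha$ it is also large in $BMO^{-1}$ at all small scales.

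For small $\alpha$, solutions are given by the results of Giga and Miyakawa \cite{GM} and of Koch and Tataru \cite{KT}. For large $\alpha$ the first results used symmetry. Planar flows were treated by Gallay and Wayne \cite{GW} and Gallagher and Gallay \cite{GG}, circles by Feng and \v Sver\'ak \cite{FS} and Gallay and \v Sver\'ak \cite{GS}, and helices later by Gancedo and Hidalgo-Torn\'e \cite{GH}. The work closest to ours is that of Bedrossian, Germain and Harrop-Griffiths \cite{BGH}. For any $\alpha$, they proved local well-posedness for smooth closed curves. They also proved global well-posedness for the straight line with small perturbations in a critical space defined through the Fourier transform along the line. See \cite{BG} for further uniqueness criteria for the line.

The proof in \cite{BGH} straightens the curve by a change of variables and treats the curvature as a subcritical error. As far as we know, for large $\alpha$ even existence has remained open for curves of critical regularity, such as a general $C^1$ curve or a line with one small corner. By contrast, corners are well understood for the binormal flow, the formal inviscid model of a filament \cite{GRV,BV}. Here we solve the viscous problem in $\dot B^1_{\infty,\infty}$.

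Our starting point is the work of Chen and Nguyen \cite{CN} on the Peskin problem for an elastic string in a Stokes flow, where the curve has the same critical spaces. Their nonlinearity is built from increments of the tangent and vanishes on a straight string. It is then enough that the curve be nearly straight at each scale separately, and that it satisfy the well-stretched condition
\[
\kappa(X)=\sup_{s\ne s'}\frac{|s-s'|}{|X(s)-X(s')|}<\infty .
\]
The increments are never summed over scales, so no Lipschitz bound is needed. Related conditions appear in \cite{CHN} for the Muskat equation with surface tension and in \cite{He} for mean curvature flow.

We use this idea as follows. Let $U$ solve the heat equation with initial value $u_0$. For a straight filament of any direction and circulation, $U\cdot\nabla U$ is a gradient, so $U$ solves \eqref{NS}. For a general curve, the error made by $U$ at time $t$ is determined by the shape of the curve at scale $\sqrt t$. It is small if the second differences of $X$ are small, even if the direction of the approximating line has no limit as $t\to0$. No change of variables is involved.

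Two further points are needed. First, the critical bound $|u|\lesssim t^{-1/2}$ leads to the divergent integral $\int_0ds/s$ in Duhamel's formula. We avoid it by averaging the bound $|U|\lesssim|\alpha|(\dist(x,\Gamma)+\sqrt s)^{-1}$ in space before integrating in time. Second, and unlike in \cite{CN}, the linearization at $U$ is not a small perturbation of a constant coefficient equation. We invert it by a blow-up argument in the manner of \cite{Si}, which reduces the problem to a Liouville theorem at the straight filament.

The rest of this section sets up the problem and states the results. Section 2 contains the weighted estimates and Section 3 the Liouville theorem. In Section 4 we bound the error and invert the linearized operator. The theorems are proved in Section 5. The appendix constructs the velocity of a rough filament.

\subsection{Formulation}

A \emph{closed filament} is a continuous injective map $X:\mathbb T\to\R^3$, where $\mathbb T=\R/2\pi\mathbb Z$. An \emph{infinite filament} is a continuous injective map $X:\R\to\R^3$ with $|X(s)|\to\infty$ as $|s|\to\infty$. Set
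\[
[X]_h=\sup_s\sup_{0<\sigma\le h}\frac{|X(s+\sigma)+X(s-\sigma)-2X(s)|}{\sigma}.
\]
Then $[X]_\infty$ is the seminorm of $\dot B^1_{\infty,\infty}$. If $X$ belongs to $(C^2)^{\dot B^1_{\infty,\infty}}$, the closure of $C^2(\mathbb T)$ for this seminorm, then $[X]_h\to0$ as $h\to0$.

We only use a geometric consequence of these conditions. Let $0<\eps\le10^{-3}$ and $0<R\le\frac1{10}\diam\Gamma$, where $R=\infty$ is allowed for infinite filaments. We call $X$ \emph{$(\eps,R)$-flat} if any $x,y\in\Gamma$ with $|x-y|\le R$ are the endpoints of a subarc lying within $\eps|x-y|$ of the segment $[x,y]$. We have
\begin{equation}\label{zygflat}
\kappa(X)\,[X]_{\kappa(X)R}\le\eps\quad\Longrightarrow\quad X\text{ is $(\eps,R)$-flat}.
\end{equation}
Indeed, $x$ and $y$ correspond to the ends of a parameter interval of length $h\le\kappa(X)|x-y|$. On this interval, successive dyadic linear interpolants of $X$ differ by at most $2^{-k-1}h[X]_h$, $k\ge1$. The sum of these numbers is at most $\eps|x-y|$.

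The velocity with unit circulation is given by the Biot--Savart law
\begin{equation}\label{BS}
u^X(x)=\frac1{4\pi}\int\frac{dX(s)\times(x-X(s))}{|x-X(s)|^3}.
\end{equation}
For flat curves, \eqref{vort} and \eqref{BS} are Young integrals; see the appendix.

Let $\mathbb P$ be the Leray projector. The kernel $K_t$ of $e^{t\Delta}\mathbb P\dv$ satisfies (see \cite{LR})
\begin{equation}\label{kernel}
|K_t(x)|\lesssim(|x|+\sqrt t)^{-4}.
\end{equation}
We write
\[
\cB F(t)=\int_0^tK_{t-s}*F(s)\,ds,\qquad B(u,v)=\cB(u\otimes v).
\]
For $T\in(0,\infty]$ we define spaces of measurable vector fields on $\R^3\times(0,T]$ by the norms
\begin{align*}
\|u\|_{\cK_T}&=\sup_{0<t\le T}\sqrt t\,\|u(t)\|_{L^\infty},\\
\|u\|_{\cE_T}&=\|u\|_{\cK_T}+\sup_{x,\;r^2\le T}\Big(\frac1{r^3}\int_0^{r^2}\!\!\int_{B_r(x)}|u|^2\,dy\,dt\Big)^{1/2}.
\end{align*}
Here $(0,\infty]$ is read as $(0,\infty)$. We put $\|b\|_{BMO^{-1}_T}=\|e^{t\Delta}b\|_{\cE_T}$; for $T=\infty$ this is a norm on $BMO^{-1}$. Koch and Tataru \cite{KT} proved that
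\begin{equation}\label{KT}
\|B(u,v)\|_{\cE_T}\lesssim\|u\|_{\cE_T}\|v\|_{\cE_T}.
\end{equation}
A \emph{mild solution} with initial value $u_0$ is a field $u\in\cE_T$ such that $u=e^{t\Delta}u_0-B(u,u)$. We use the classical facts that bounded mild solutions are unique and smooth \cite{KNSS}. In particular, $t^{(k+1)/2}\|\nabla^ku(t)\|_{L^\infty}$ is bounded in terms of $k$ and $\|u\|_{\cK_T}$.

Unless stated otherwise, the constants in $\lesssim$ are absolute. We fix a radial mollifier $\rho\ge0$ supported in $B_1$. We set $\rho_\vartheta=\vartheta^{-3}\rho(\cdot/\vartheta)$ for $\vartheta>0$, and let $\rho_0$ be the Dirac mass.

\subsection{Formulation near the diffusing filament}

Let $u_0=\alpha u^X+b$ and $U=\alpha e^{t\Delta}u^X$. Then $u=U+w$ is a mild solution if and only if
\begin{equation}\label{weq}
w+L_Uw=e^{t\Delta}b-B(U,U)-B(w,w),\qquad L_Uw:=B(U,w)+B(w,U).
\end{equation}
Write $x=(x_h,z)\in\R^2\times\R$. The velocity of the vertical axis is $V_0=(-x_2,x_1,0)/(2\pi|x_h|^2)$. By a \emph{straight vortex} we mean a field
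\begin{equation}\label{straight}
V=\alpha e^{t\Delta}(\rho_\vartheta*V_0),\qquad\alpha\in\R,\quad\vartheta\ge0.
\end{equation}
For $\vartheta=0$ this is the self-similar Lamb--Oseen vortex. Each $V$ is azimuthal, and $|V|$ depends only on $|x_h|$ and $t$. Hence $\dv(V\otimes V)=-|V|^2x_h/|x_h|^2$ is a curl free field in $L^2(\R^2)$, and
\begin{equation}\label{null}
B(V,V)=0.
\end{equation}

\subsection{Main results}

In the following statements $U=\alpha e^{t\Delta}u^X$, and $b$ is divergence free.

\begin{theorem}[Local existence]\label{local}
For every $\alpha\in\R$ there exist $\eps_0,\eta>0$ with the following property. Let $X$ be a closed filament which is $(\eps_0,R)$-flat for some $R$. Then there is $T_0>0$ such that, if $T\le T_0$ and $\|b\|_{BMO_T^{-1}}\le\eps_0$, there is exactly one mild solution of \eqref{NS} on $(0,T]$ with initial value $\alpha u^X+b$ and
\[
\|u-U\|_{\cE_T}\le\eta .
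\]
It satisfies $t^{(k+1)/2}\|\nabla^ku(t)\|_{L^\infty}\le C_{\alpha,k}$ for all $k\ge0$, and the map $b\mapsto u$ is Lipschitz from $BMO_T^{-1}$ to $\cE_T$.
\end{theorem}

By \eqref{zygflat}, the theorem applies whenever $\kappa(X)\lim_{h\to0}[X]_h<\eps_0$. This gives a result without any smallness assumption. It covers every $C^1$ embedding of the circle.

\begin{corollary}\label{cor}
Let $X\in(C^2)^{\dot B^1_{\infty,\infty}}$ satisfy $\kappa(X)<\infty$, and let $\alpha\in\R$ and $b\in L^3(\R^3)$. For some $T>0$ there is a unique mild solution on $(0,T]$ with initial value $\alpha u^X+b$ such that $\|u-U\|_{\cE_t}\to0$ as $t\to0$.
\end{corollary}

\begin{theorem}[Global existence]\label{global}
Let $\alpha\in\R$, and let $\eps_0,\eta$ be as above. Let $X$ be an $(\eps_0,\infty)$-flat infinite filament, for instance one with $\kappa(X)[X]_\infty\le\eps_0$. If $\|b\|_{BMO^{-1}_\infty}\le\eps_0$, then:

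\noindent\textbf{1)} The conclusions of Theorem \ref{local} hold with $T=\infty$.

\noindent\textbf{2)} For $b=0$ we have $|u(x,t)|\le C_\alpha(\dist(x,\Gamma)+\sqrt t)^{-1}$.
\end{theorem}

The theorem applies to every graph $X(s)=(f(s),s)$ with $f:\R\to\R^2$ continuous and $[f]_\infty\le\eps_0$. For the corner $f(s)=(\frac{\eps_0}2|s|,0)$ and $b=0$, uniqueness implies that $u$ is self-similar. If a component of $f$ is a small multiple of the Weierstrass function $\sum_{k\ge0}2^{-k}\cos(2^ks)$, then every subarc has infinite length and the initial vorticity is not a measure. For $f=0$ we obtain the stability of the Lamb--Oseen vortex under all small perturbations in $BMO^{-1}$.

The next statement gives a pointwise uniqueness criterion. It also shows that our solution depends continuously on the curve, and that it is the limit of smooth vortex tubes.

\begin{proposition}[Uniqueness and stability]\label{stab}
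Let $u$ be the solution of Theorem \ref{local} with $b=0$.

\noindent\textbf{1)} For some $C$ we have $|u|\le C+C(\dist(x,\Gamma)+\sqrt t)^{-1}$. Any mild solution $\bar u$ with the same initial value which satisfies a bound of this form and $\|\bar u-U\|_{\cK_T}\le\eta$ is equal to $u$.

\noindent\textbf{2)} Let $X_j$ be $(\eps_0,R)$-flat closed filaments, bounded in $C^{3/4}$, that converge uniformly to $X$. Let $\vartheta_j\ge0$ tend to $0$. Then the solutions with initial values $\alpha\rho_{\vartheta_j}*u^{X_j}$ exist on a common interval $(0,T']$, and converge to $u$ locally uniformly in $\R^3\times(0,T']$. For $\vartheta_j>0$ we mean the classical solution, and for $\vartheta_j=0$ that of Theorem \ref{local}.
\end{proposition}

Every flat closed filament has a $C^{3/4}$ parametrization, so one may always take $X_j=X$ in \textbf{2)}.

Our data are large in the Koch--Tataru space. For general large data in that space uniqueness fails, as shown by Coiculescu and Palasek \cite{CP}. Jia and \v Sver\'ak \cite{JS} related well-posedness near a large self-similar solution to the spectrum of the linearization, and Proposition \ref{liouville} below plays the role of their spectral condition. As in \cite{BGH}, our uniqueness statements concern solutions close to the expected profile. The constant $\eps_0$ comes from compactness and is not explicit, and we make no claim about large corners.

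\section{Preliminaries}

We first isolate the properties of $u^X$ that are used. Let $M>0$, $0<\eps\le\frac1{100}$ and $R\in(0,\infty]$. A divergence free field $a\in L^1_{loc}(\R^3)$ belongs to $\cF(M,\eps,R)$ if there is a nonempty closed set $\Gamma$ such that:
\begin{itemize}
\item[(F1)] for every $x\in\Gamma$ and every finite $r\le R$, the set $\Gamma\cap B_r(x)$ lies within $\eps r$ of a line through $x$;
\item[(F2)] $\curl a=0$ and $|a|\le M/d$ in $\R^3\setminus\Gamma$, where $d(x)=\min\{\dist(x,\Gamma),R\}$.
\end{itemize}
The class grows if $\eps$ is increased or $R$ is decreased. It is invariant under rigid motions, and the scaling $a\mapsto\lambda a(\lambda\,\cdot)$ only replaces $R$ by $R/\lambda$.

\begin{lemma}\label{filament}
There is an absolute constant $M_0$ such that the following hold.

\noindent\textbf{1)} If $X$ is closed and $(\eps,R)$-flat, then $u^X\in\cF(M_0,8\eps,R')$. Here $R'>0$ depends only on $R$ and on a number $N$ such that $\Gamma$ can be cut into $N$ arcs of diameter at most $R$.

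\noindent\textbf{2)} If $X$ is infinite and $(\eps,\infty)$-flat, then $u^X\in\cF(M_0,8\eps,\infty)$.

\noindent In both cases $\Gamma$ is the image of $X$, and $u_0=\alpha u^X$ satisfies \eqref{vort}.
\end{lemma}

The proof is given in the appendix. For a set $\Gamma$ satisfying (F1) we define
\[
W_t(x)=\frac1{d(x)+\sqrt t},\qquad\|u\|_{\cY_T}=\sup_{x,\;0<t\le T}\frac{|u(x,t)|}{W_t(x)}.
\]
Note that $\|u\|_{\cK_T}\le\|u\|_{\cY_T}$. The covering argument in the next lemma goes back to Mattila and Vuorinen \cite{MV}.

\begin{lemma}\label{weight}
Let $\Gamma$ satisfy {\rm(F1)}.

\noindent\textbf{1)} For $x\in\Gamma$ and $0<h\le r\le R/2$,
\[
|\{y\in B_r(x):d(y)\le h\}|\lesssim(rh)^{3/2}.
\]
\textbf{2)} For $x\in\R^3$, $r>0$ and $s\ge0$,
\[
\fint_{B_r(x)}W_s\,dy\lesssim\frac1{d(x)+\min\{r,R\}+\sqrt s}.
\]
\textbf{3)} For $x\in\R^3$ and $0\le s<t\le R^2$,
\[
\int_{\R^3}\frac{W_s(y)\,dy}{(|x-y|+\sqrt{t-s})^4}\lesssim\frac{W_t(x)}{\sqrt{t-s}}.
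\]
\end{lemma}

\begin{proof}
\textbf{1)} For $x\in\Gamma$ and $r\le R$, take a maximal $\frac r{25}$-separated subset of $\Gamma\cap B_r(x)$. Its projection on the line in (F1) is $\frac r{50}$-separated, so it has at most $125$ points. By iteration, $\Gamma\cap B_r(x)$ is covered by $25^{3k/2}$ balls of radius $25^{-k}r$ centred on $\Gamma$. Hence, for $h\le r\le R/2$, the set $\Gamma\cap B_{2r}(x)$ is covered by $C(r/h)^{3/2}$ balls of radius $h$. The doubled balls cover the set in question.

\textbf{2)} Since $W_s\le\min\{d^{-1},s^{-1/2}\}$, it suffices to consider $s=0$. Let $r\le R/6$. If $d(x)\ge2r$, then $d\ge d(x)/2$ on $B_r(x)$ and the bound is clear. Otherwise $B_r(x)\subset B_{3r}(x')$ for some $x'\in\Gamma$, and \textbf{1)} gives
\[
\int_{B_{3r}(x')}d^{-1}dy\lesssim\sum_{k\ge0}(2^{-k}r)^{-1}2^{-3k/2}r^3\lesssim r^2.
\]
For $r>R/6$ we cover $B_r(x)$ by $C(r/R)^3$ balls of radius $R/6$ and use $d\le R$.

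\textbf{3)} Let $r_k=2^k\sqrt{t-s}$. The integral is at most $C(t-s)^{-1/2}\sum_{k\ge0}2^{-k}\fint_{B_{r_k}(x)}W_s$. We conclude by \textbf{2)}, because $\min\{r_k,R\}+\sqrt s\ge\sqrt t$.
\end{proof}

\begin{lemma}\label{bilinear}
Let $\Gamma$ satisfy {\rm(F1)} and let $T\le R^2$. Then
\begin{gather}
\|B(u,v)\|_{\cY_T}+\|B(v,u)\|_{\cY_T}\lesssim\|u\|_{\cY_T}\|v\|_{\cK_T},\label{bil}\\
\|u\|_{\cE_T}\lesssim\|u\|_{\cK_T}^{1/2}\|u\|_{\cY_T}^{1/2}\le\|u\|_{\cY_T}.\label{interp}
\end{gather}
Moreover, if $|a|\le M/d$ and $\vartheta\ge0$, then
\begin{equation}\label{Ubound}
\|e^{t\Delta}(\rho_\vartheta*a)\|_{\cY_T}\lesssim M.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $|F(s)|\le s^{-1/2}W_s$. By \eqref{kernel} and Lemma \ref{weight},
\begin{equation}\label{slice}
\big(|K_{t-s}|*|F(s)|\big)(x)\lesssim\frac{W_t(x)}{\sqrt{s(t-s)}}.
\end{equation}
Integrating in $s$ gives \eqref{bil}. Next, $|u|^2\le\|u\|_{\cK_T}\|u\|_{\cY_T}t^{-1/2}d^{-1}$, and the integral of $t^{-1/2}d^{-1}$ over $B_r(x)\times(0,r^2)$ is at most $Cr^3$ for $r\le R$. This proves \eqref{interp}. Finally, the heat kernel is at most $C\sqrt t(|x|+\sqrt t)^{-4}$. So part \textbf{3)} of Lemma \ref{weight} with $s=0$ gives $|e^{t\Delta}a|\lesssim MW_t$, and part \textbf{2)} gives $\rho_\vartheta*W_t\lesssim W_t$.
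\end{proof}

The following lemma lets us pass to the limit in Duhamel's formula down to time zero.

\begin{lemma}\label{limit}
Let $\Gamma_j$ satisfy {\rm(F1)} with $R_j\ge1$, and denote the weights by $W^j$. Let $F_j$ be tensor fields with $|F_j(s)|\le As^{-1/2}W^j_s$ for $s\le1$. Suppose that $F_j\rightharpoonup F$ weakly-$*$ in $L^\infty(\R^3\times(\tau,1))$ for every $\tau>0$. Then $\cB F_j(x_j,t)\to\cB F(x,t)$ whenever $x_j\to x$ and $t\in(0,1]$.
\end{lemma}

\begin{proof}
Let $\tau<t/2$. By \eqref{slice}, we have $\int_0^\tau|K_{t-s}|*|F_j(s)|\,ds\lesssim A\sqrt\tau/t$ everywhere. By weak lower semicontinuity the same holds for $F$. The integrals over $(\tau,t)$ converge, because $K_{t-s}(x_j-y)\to K_{t-s}(x-y)$ in $L^1(\R^3\times(\tau,t))$. Now let $\tau\to0$.
\end{proof}

\section{The linearized equation at a straight filament}

In this section $\Gamma$ is the vertical axis, $R=\infty$, and $V$ is a straight vortex \eqref{straight}. We consider solutions $w\in\cK_1$ of
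\begin{equation}\label{lin}
w+L_Vw=0,
\end{equation}
always using the representative for which \eqref{lin} holds at every point. By \eqref{bil} and \eqref{Ubound},
\begin{equation}\label{gain}
\|w\|_{\cY_\tau}\lesssim|\alpha|\,\|w\|_{\cK_\tau},\qquad0<\tau\le1.
\end{equation}
For $t\ge\tau>0$ all derivatives of $V$ are bounded. So for $t>0$ the field $w$ is smooth and divergence free, and its derivatives are bounded away from $t=0$.

We begin with solutions independent of $z$. In the next two lemmas $x\in\R^2$, $\langle x\rangle=1+|x|$, and constants may depend on $\alpha$ and $\|w\|_{\cK_1}$.

\begin{lemma}\label{decay}
Let $\vartheta=0$, and let $w\in\cK_1$ be a solution of \eqref{lin} independent of $z$. Then
\[
\sqrt t\,|w(x,t)|+t\,|\nabla w(x,t)|\lesssim\langle x/\sqrt t\rangle^{-5/2}.
\]
\end{lemma}

\begin{proof}
On fields independent of $z$, the operator $K_t*$ is a convolution in $\R^2$ with a kernel bounded by $C(|x|+\sqrt t)^{-3}$. We claim that for $2\le\beta\le\frac52$,
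\begin{equation}\label{boot}
|F(y,s)|\le s^{-1}\langle y/\sqrt s\rangle^{-\beta}\quad\Longrightarrow\quad|\cB F(x,t)|\lesssim t^{-1/2}\langle x/\sqrt t\rangle^{-\beta}.
\end{equation}
By scaling we take $t=1$. For $|x|\le1$ the claim follows from \eqref{slice}. Let $|x|\ge1$. Where $|y|\ge|x|/2$ we have $|F|\lesssim|x|^{-\beta}$, and the kernel is integrable on $\R^2\times(0,1)$. Where $|y|\le|x|/2$, the kernel is at most $C|x|^{-3}$ and $|F|\le s^{-1/4}|y|^{-3/2}$, so this region contributes at most $C|x|^{-5/2}$. This proves \eqref{boot}.

Let $F=V\otimes w+w\otimes V$, so that $w=-\cB F$. By \eqref{Ubound} and \eqref{gain} we may apply \eqref{boot} with $\beta=2$. The resulting bound on $w$ allows us to apply it again with $\beta=\frac52$. This gives the estimate for $w$.

Since $V$ is self-similar, it is enough to estimate $\nabla w$ at $t=1$. Let $\|f\|_*=\sup\langle x\rangle^{5/2}|f|$. Splitting as above, we see that $K_t*$ and $\nabla e^{t\Delta}$ have norm at most $Ct^{-1/2}$ for $\|\cdot\|_*$ when $t\le1$. Apply a difference quotient $D_h$ with $|h|\le1$ to Duhamel's formula started at time $\frac12$. We get
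\[
\|D_hw(t)\|_*\lesssim(t-\tfrac12)^{-1/2}+\int_{1/2}^t(t-s)^{-1/2}\big(1+\|D_hw(s)\|_*\big)\,ds.
\]
The singular Gronwall lemma bounds $\|D_hw(1)\|_*$ uniformly in $h$.
\end{proof}

The energy argument in Step 3 of the next proof is due to Gallay and Wayne \cite{GW}.

\begin{lemma}\label{planar}
Under the assumptions of Lemma \ref{decay}, $w=0$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} On fields independent of $z$, the projector $\mathbb P$ does not change the third component. Since $V_3=0$, we have $\partial_tw_3+\dv(Vw_3)=\Delta w_3$. Hence $\|w_3(t)\|_{L^1(\R^2)}$ is nonincreasing. By Lemma \ref{decay} it is $O(\sqrt t)$, so $w_3=0$.

\textbf{Step 2.} Let $\xi=x/\sqrt t$ and $\tau=\log t\le0$. Write
\[
(w_1,w_2)=t^{-1/2}v(\xi,\tau),\qquad f=\partial_1v_2-\partial_2v_1,\qquad(V_1,V_2)=\alpha t^{-1/2}v^G(\xi).
\]
The field $v^G$ is azimuthal and its curl is $G=\frac1{4\pi}e^{-|\xi|^2/4}$. Taking the curl of \eqref{lin}, we obtain
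\begin{equation}\label{feq}
\partial_\tau f-\mathcal Lf+\alpha v^G\cdot\nabla f=-\alpha v\cdot\nabla G,\qquad\mathcal L=\Delta+\tfrac12\xi\cdot\nabla+1.
\end{equation}
By Lemma \ref{decay}, $|v|+|f|\lesssim\langle\xi\rangle^{-5/2}$ uniformly in $\tau$. In particular $\int f\,d\xi=0$, by Stokes' theorem.

We show that $f$ has Gaussian decay. The functions $h_1=e^{-|\xi|^2/5}$ and $h_2=|\xi|^{-5/2}$ are radial, so $v^G\cdot\nabla h_i=0$. For $|\xi|\ge10$,
\[
\mathcal Lh_1=\Big(\frac15-\frac{|\xi|^2}{25}\Big)h_1\le-3h_1,\qquad\mathcal Lh_2=\Big(\frac{25}{4|\xi|^2}-\frac14\Big)h_2\le-\frac18h_2.
\]
Also $|\alpha v\cdot\nabla G|\lesssim h_1$. Fix $\tau_0<0$ and consider the region $|\xi|\ge10$, $\tau_0\le\tau\le0$. For a large constant $A$ independent of $\tau_0$, the function
\[
H=Ah_1+Ae^{-(\tau-\tau_0)/8}h_2
\]
satisfies $(\partial_\tau-\mathcal L+\alpha v^G\cdot\nabla)(H\pm f)\ge0$ in this region, and $H\pm f\ge0$ on its parabolic boundary. Moreover $H\pm f\to0$ as $|\xi|\to\infty$, uniformly in $\tau$. The maximum principle gives $|f|\le H$. Letting $\tau_0\to-\infty$, we find $|f|\lesssim e^{-|\xi|^2/5}$ on $\R^2\times(-\infty,0]$. By interior parabolic estimates in the original variables, $\nabla f$, $\nabla^2f$ and $\partial_\tau f$ are $O(e^{-|\xi|^2/6})$.

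\textbf{Step 3.} By Step 2, $E(\tau)=\int f^2G^{-1}d\xi$ is bounded on $(-\infty,0]$, and we may test \eqref{feq} with $f/G$. The transport term gives zero, since $\dv(v^G/G)=0$. For the right hand side, write $v^\perp=(-v_2,v_1)$ and $S=v\otimes v-\frac12|v|^2\mathrm{Id}$. Then $fv^\perp=\dv S$, and
\[
\int\frac fG\,v\cdot\nabla G=-\frac12\int f\,\xi\cdot v=-\frac12\int\xi^\perp\cdot\dv S=0,
\]
because $S=O(\langle\xi\rangle^{-5})$ is symmetric and $\nabla\xi^\perp$ is antisymmetric. Finally $\mathcal Lf=\dv(G\nabla(f/G))$. As $\int f=0$, the Gaussian Poincar\'e inequality yields
\[
E'=-2\int G\,|\nabla(f/G)|^2d\xi\le-E.
\]
Thus $E(\tau)\le e^{\tau_0-\tau}E(\tau_0)$, and letting $\tau_0\to-\infty$ gives $f=0$. So $v$ is harmonic and decays at infinity, which implies $v=0$.
\end{proof}

To remove the restriction on $z$, we use that bounded vertical frequencies become negligible as $t\to0$. The same observation underlies the linear analysis in \cite{BGH}.

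\begin{proposition}\label{liouville}
For every straight vortex $V$, the only solution $w\in\cK_1$ of \eqref{lin} is $w=0$.
\end{proposition}

\begin{proof}
If $\vartheta>0$, then $V$ is bounded. Hence $\|w(t)\|_{L^\infty}\le C\int_0^t(t-s)^{-1/2}\|w(s)\|_{L^\infty}ds$, and $w=0$. Let $\vartheta=0$. The same argument shows that a solution which vanishes on some interval $(0,\tau]$ vanishes identically.

Suppose that $w\ne0$. Equation \eqref{lin} commutes with translations in $z$. After a convolution in $z$ with a suitable Schwartz function, we may therefore assume that $w\neq0$ has vertical frequencies in a bounded interval $[-N,N]$. Bernstein's inequality gives $\|\partial_zw(t)\|_{L^\infty}\lesssim N\|w(t)\|_{L^\infty}$.

By the first paragraph, $m_j=\|w\|_{\cK_{1/j}}>0$ for all $j$. Choose $t_j\le1/j$ and points $(y_j,z_j)\in\R^2\times\R$ with $\sqrt{t_j}\,|w(y_j,z_j,t_j)|\ge m_j/2$. By \eqref{gain}, the points $x_j=(y_j/\sqrt{t_j},0)$ are bounded. Define
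\[
w_j(x,t)=m_j^{-1}\sqrt{t_j}\;w\big(\sqrt{t_j}\,x+(0,z_j),\,t_jt\big).
\]
Since $V$ is self-similar and independent of $z$, each $w_j$ solves \eqref{lin}. Moreover,
\[
\|w_j\|_{\cK_1}\le1,\qquad\|\partial_zw_j\|_{\cK_1}\lesssim N\sqrt{t_j},\qquad|L_Vw_j(x_j,1)|\ge\tfrac12.
\]
Along a subsequence, $x_j\to x_*$ and $\sqrt t\,w_j\rightharpoonup\sqrt t\,w_*$ weakly-$*$ in $L^\infty$, with $w_*$ independent of $z$. By Lemma \ref{limit}, $w_*$ solves \eqref{lin} and $|L_Vw_*(x_*,1)|\ge\frac12$. This contradicts Lemma \ref{planar}.
\end{proof}

\section{The main estimates}

We call a pair $(U,T)$ \emph{$(M,\eps)$-admissible} if
\[
U=e^{t\Delta}(\rho_\vartheta*a),\qquad a\in\cF(M,\eps,R),\qquad\vartheta\ge0,\qquad\sqrt T\le\eps R.
\]
The case $T=R=\infty$ is included. Admissibility is preserved by rigid motions and by the Navier--Stokes scaling. By Lemma \ref{bilinear}, admissible pairs satisfy
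\begin{equation}\label{basic}
\|U\|_{\cY_T}\lesssim M,\qquad\|B(U,U)\|_{\cY_T}\lesssim M^2,\qquad\|L_Uw\|_{\cY_T}\lesssim M\|w\|_{\cK_T}.
\end{equation}

\subsection{Blow-up limits}

\begin{lemma}\label{blowup}
Let $(U_j,1)$ be $(M,\eps_j)$-admissible, with $\eps_j\to0$ and $0\in\Gamma_j$. After rotations and passage to a subsequence, $U_j$ converges pointwise on $\R^3\times(0,1]$ to a straight vortex.
\end{lemma}

\begin{proof}
We have $R_j\ge1/\eps_j$. Apply (F1) at the origin with $r=\eps_j^{-1/2}$, and rotate the line to the vertical axis. Then
\[
d_j(x)\ge\min\{|x_h|-\eps_j^{1/2},\ \eps_j^{-1/2}-|x|\}.
\]
The fields $a_j$ are harmonic outside $\Gamma_j$. So a subsequence converges locally uniformly off the axis to a field $a$ with $|a|\le M/|x_h|$. By part \textbf{1)} of Lemma \ref{weight}, the sequence $a_j$ is bounded in $L^{5/4}_{loc}$. Hence $a_j\to a$ in $L^1_{loc}(\R^3)$. It follows that $\dv a=0$ in $\R^3$ and that $\curl a$ is supported on the axis.

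Let $\chi_\delta(x_h)$ be a standard cutoff, equal to $1$ for $|x_h|\le\delta$ and to $0$ for $|x_h|\ge2\delta$. For a test field $\phi$,
\[
|\langle\curl a,\phi\rangle|=\lim_{\delta\to0}\Big|\int a\cdot\curl(\chi_\delta\phi)\,dx\Big|\lesssim M\int_\R|\phi(0,z)|\,dz.
\]
Thus $\langle\curl a,\phi\rangle=\int\mu(z)\cdot\phi(0,z)\,dz$ for some $\mu\in L^\infty(\R;\R^3)$. This vanishes when $\phi$ is a gradient, which forces $\mu=(0,0,\alpha)$ with $\alpha$ constant. Therefore $a-\alpha V_0$ is harmonic in $\R^3$. Its averages over balls of radius $r$ are $O(1/r)$, so $a=\alpha V_0$.

By Lemma \ref{weight}, the integrals of $|a_j|$ over unit balls are uniformly bounded. Hence $e^{t\Delta}a_j\to\alpha e^{t\Delta}V_0$ locally uniformly in $x$ for each $t>0$. We may assume that $\vartheta_j\to\vartheta\in[0,\infty]$. If $\vartheta<\infty$, then $U_j$ converges to \eqref{straight}. If $\vartheta=\infty$, then $|U_j|\lesssim M/\min\{\vartheta_j,R_j\}\to0$, and the limit is the straight vortex with zero circulation.
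\end{proof}

\subsection{Estimate of the error term}

\begin{proposition}\label{error}
For all $M,\delta>0$ there is $\eps>0$ such that $\|B(U,U)\|_{\cE_T}\le\delta$ for every $(M,\eps)$-admissible pair $(U,T)$.
\end{proposition}

\begin{proof}
By \eqref{interp} and \eqref{basic}, it suffices to prove this with $\cK_T$ in place of $\cE_T$. If that fails, there are $(M,\eps_j)$-admissible pairs $(U_j,T_j)$ with $\eps_j\to0$, and points with $t_j\le T_j$ such that
\[
\sqrt{t_j}\,|B(U_j,U_j)(x_j,t_j)|\ge\delta .
\]
We rescale so that $t_j=1$. By \eqref{basic}, $d_j(x_j)\lesssim M^2/\delta$. Since $R_j\to\infty$, the distance from $x_j$ to $\Gamma_j$ is bounded. We translate a nearest point of $\Gamma_j$ to the origin and apply Lemma \ref{blowup}. Along a subsequence, $x_j\to x_*$ and $U_j\to V$. Lemma \ref{limit} gives $|B(V,V)(x_*,1)|\ge\delta$, which contradicts \eqref{null}.
\end{proof}

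\subsection{Inversion of the linearized operator}

\begin{proposition}\label{inverse}
For every $M>0$ there are $\eps,C_1>0$ with the following property. For every $(M,\eps)$-admissible pair $(U,T)$, the operator $I+L_U$ is invertible on each of $\cK_T$, $\cE_T$ and $\cY_T$, and its inverse has norm at most $C_1$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We claim that, for suitable $\eps$ and $C$ depending on $M$,
\begin{equation}\label{apriori}
\|w\|_{\cK_T}\le C\|w+L_Uw\|_{\cK_T}\qquad\text{for all }w\in\cK_T.
\end{equation}
Otherwise there are $(M,\eps_j)$-admissible pairs $(U_j,T_j)$ with $\eps_j\to0$, and fields $w_j$ with
\[
\|w_j\|_{\cK_{T_j}}=1,\qquad\|w_j+L_{U_j}w_j\|_{\cK_{T_j}}\to0.
\]
For large $j$ choose $(x_j,t_j)$ with $\sqrt{t_j}\,|L_{U_j}w_j(x_j,t_j)|\ge\frac12$. We rescale so that $t_j=1$ and restrict to $(0,1]$. By \eqref{basic}, $d_j(x_j)\lesssim M$. As in the previous proof, after rigid motions and along a subsequence, $x_j\to x_*$ and $U_j$ converges pointwise to a straight vortex $V$. We may also assume that $\sqrt t\,w_j\rightharpoonup\sqrt t\,w$ weakly-$*$ in $L^\infty$.

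For $t\ge\tau>0$ the fields $U_j$ are uniformly bounded, so $U_j\otimes w_j\rightharpoonup V\otimes w$ weakly-$*$ there. By Lemma \ref{limit}, $L_{U_j}w_j\to L_Vw$ pointwise, and $|L_Vw(x_*,1)|\ge\frac12$. Since $L_{U_j}w_j$ is bounded in $\cK_1$, we may pass to the weak limit and obtain $w+L_Vw=0$. Proposition \ref{liouville} gives $w=0$, a contradiction.

\textbf{Step 2.} For $\theta\in[0,1]$ the pair $(\theta U,T)$ is also $(M,\eps)$-admissible, and $L_{\theta U}=\theta L_U$. So \eqref{apriori} holds for all the operators $I+\theta L_U$. By the method of continuity, $I+L_U$ is invertible on $\cK_T$. Finally,
\[
(I+L_U)^{-1}=I-L_U(I+L_U)^{-1}.
\]
By \eqref{basic}, the last term maps $\cK_T$ to $\cY_T$ with norm depending only on $M$. The embeddings $\cY_T\subset\cE_T\subset\cK_T$ have absolute constants, so the inverse is bounded on all three spaces.
\end{proof}

\section{Proof of the main theorems}

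All the results follow from one statement about admissible pairs.

\begin{theorem}\label{general}
For every $M>0$ there are $\eps_1,\eta,C>0$ such that the following hold for every $(M,\eps_1)$-admissible pair $(U,T)$, where $U=e^{t\Delta}(\rho_\vartheta*a)$.

\noindent\textbf{1)} If $b$ is divergence free and $\|b\|_{BMO_T^{-1}}\le\eps_1$, there is exactly one mild solution $u$ with initial value $\rho_\vartheta*a+b$ and $\|u-U\|_{\cE_T}\le\eta$. It is a Lipschitz function of $b$, and
\begin{equation}\label{size}
\|u-U\|_{\cE_T}\le C\big(\|b\|_{BMO_T^{-1}}+\|B(U,U)\|_{\cE_T}\big).
\end{equation}
\textbf{2)} If $b=0$, then $\|u\|_{\cY_T}\le C$. Moreover, $u$ is the only mild solution in $\cY_T$ with this initial value and with $\|u-U\|_{\cK_T}\le\eta$.
\end{theorem}

\begin{proof}
Let $C_0$ be a constant for both \eqref{KT} and \eqref{bil}. Let $C_1$ be as in Proposition \ref{inverse}, and set $\eta=(4C_0C_1)^{-1}$. By Proposition \ref{error} we can choose $\eps_1$ so small that Proposition \ref{inverse} applies and $g=e^{t\Delta}b-B(U,U)$ satisfies $C_1\|g\|_{\cE_T}\le\eta/2$.

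\textbf{1)} Equation \eqref{weq} says that $w=u-U$ is a fixed point of
\[
\Phi(w)=(I+L_U)^{-1}\big(g-B(w,w)\big).
\]
On the closed ball of radius $\eta$ in $\cE_T$ we have
\[
\|\Phi(w)\|_{\cE_T}\le C_1\|g\|_{\cE_T}+\tfrac14\|w\|_{\cE_T}\le\eta,\qquad\|\Phi(w)-\Phi(\bar w)\|_{\cE_T}\le\tfrac12\|w-\bar w\|_{\cE_T}.
\]
So $\Phi$ has a unique fixed point in this ball. It satisfies $\|w\|_{\cE_T}\le2C_1\|g\|_{\cE_T}$ and is a $2C_1$-Lipschitz function of $b$.

\textbf{2)} Since $\|w\|_{\cK_T}\le\|w\|_{\cE_T}\le\eta$, the map $v\mapsto B(v,w)$ has norm at most $(4C_1)^{-1}$ on both $\cE_T$ and $\cY_T$. Hence the linear equation
\[
v+L_Uv+B(v,w)=-B(U,U)
\]
has a solution in $\cY_T\subset\cE_T$ with $\|v\|_{\cY_T}\lesssim C_1M^2$, and it has only one solution in $\cE_T$. As $w$ is a solution, $w=v$. Together with \eqref{basic} this bounds $\|u\|_{\cY_T}$.

Let $U+\bar w\in\cY_T$ be another solution, with $\|\bar w\|_{\cK_T}\le\eta$. Then
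\[
(I+L_U)(w-\bar w)=-B(w-\bar w,w)-B(\bar w,w-\bar w).
\]
By \eqref{bil}, $\|w-\bar w\|_{\cY_T}\le\frac12\|w-\bar w\|_{\cY_T}$, so $\bar w=w$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{local} and \ref{global}]
Apply Theorem \ref{general} with $M=M_0(1+|\alpha|)$, and put $\eps_0=\min\{\eps_1/8,10^{-3}\}$. By Lemma \ref{filament}, $\alpha u^X\in\cF(M,\eps_1,R')$, where $R'=\infty$ for an infinite filament. So $(U,T)$ is $(M,\eps_1)$-admissible for $T\le T_0:=(\eps_1R')^2$, and Theorem \ref{general} gives the solution. Since $\|u\|_{\cK_T}\lesssim M+\eta$, the bounds on $\nabla^ku$ follow from the smoothing of bounded mild solutions. Part \textbf{2)} of Theorem \ref{global} is the bound in $\cY_\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{zygflat}, for every small $\eps$ the curve is $(\eps,R_\eps)$-flat for some $R_\eps>0$. By Lemma \ref{filament}, the pair $(U,t)$ is then $(M,8\eps)$-admissible for all small $t$, with $M$ independent of $\eps$. Proposition \ref{error} gives $\|B(U,U)\|_{\cE_t}\to0$ as $t\to0$. Also $\|b\|_{BMO_t^{-1}}\to0$, because $L^3$ embeds in $BMO^{-1}$ and bounded fields are dense in $L^3$.

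Thus Theorem \ref{local} gives a solution for small $T$. Estimate \eqref{size}, applied on $(0,t]$, shows that $\|u-U\|_{\cE_t}\to0$. Two solutions with this property agree on a short interval by Theorem \ref{local}, and afterwards by the uniqueness of bounded mild solutions.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stab}]
Since $R'$ and $T$ are finite, the pointwise bound in \textbf{1)} is equivalent to membership in $\cY_T$. So \textbf{1)} follows from Theorem \ref{general}.

For \textbf{2)}, the $C^{3/4}$ bound lets us use the same $N$, and hence the same $R'$, for $X$ and all $X_j$ in Lemma \ref{filament}. Let $T'=\min\{T,(\eps_1R')^2\}$ and $U_j=\alpha e^{t\Delta}(\rho_{\vartheta_j}*u^{X_j})$. Theorem \ref{general} gives solutions $u_j$ on $(0,T']$ with
\[
\|u_j-U_j\|_{\cE_{T'}}\le\eta,\qquad|u_j(t)|\le CW^j_t.
\]
If $\vartheta_j>0$, the classical solution and $U_j$ are bounded near $t=0$. Their difference is then small in $\cE_t$ for small $t$, so the classical solution coincides with $u_j$.

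Young integrals are continuous under uniform convergence with bounded $C^{3/4}$ norms. Hence the vorticities \eqref{vort} of $X_j$ converge to that of $X$, with supports in a fixed ball, and $u^{X_j}\to u^X$ in distributions. The integrals of $|u^{X_j}|$ over unit balls are uniformly bounded, so $U_j\to U$ pointwise.

By smoothing, every subsequence of $u_j$ has a further subsequence that converges locally uniformly in $\R^3\times(0,T']$. By Lemma \ref{limit}, rescaled to $T'=1$, the limit $\bar u$ satisfies $\bar u=U-B(\bar u,\bar u)$. Fatou's lemma gives $\|\bar u-U\|_{\cE_{T'}}\le\eta$. Therefore $\bar u=u$, and the whole sequence converges.
\end{proof}

\section{Appendix}

We prove Lemma \ref{filament}. Young integrals were used for rough filaments, with a regularized Biot--Savart kernel, in \cite{BGR}. We need the following form of Young's theorem \cite{Yo}. If $Y\in C^{3/4}([0,1];\R^3)$ and $\phi$ is Lipschitz on the image of $Y$, then the Riemann sums for $\int\phi(Y)\cdot dY$ converge, and
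\begin{equation}\label{young}
\Big|\int_0^1\phi(Y)\cdot dY\Big|\lesssim\|Y\|_{\dot C^{3/4}}\sup|\phi|+\|Y\|^2_{\dot C^{3/4}}\operatorname{Lip}\phi .
\end{equation}
The supremum and the Lipschitz constant are taken on the image. As a limit of Riemann sums, the integral is additive and invariant under increasing reparametrizations.

\begin{proof}[Proof of Lemma \ref{filament}]
Call a compact subarc \emph{short} if its diameter is at most $R$. A short arc with chord length $\ell$ lies within $\eps\ell$ of its chord. Otherwise $X$ would be closed and the complementary arc would have this property, which gives $\diam\Gamma\le3R$, a contradiction.

\textbf{Step 1: property (F1).} Let $x\in\Gamma$ and $r\le R/4$. Follow the curve from $x$ in both directions until it first meets $\partial B_{2r}(x)$. This gives a short arc $\gamma_{x,r}$. Every point of $\Gamma\cap B_r(x)$ is joined to $x$ by an arc inside $B_{2r}(x)$, so
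\begin{equation}\label{onearc}
\Gamma\cap B_r(x)\subset\gamma_{x,r}.
\end{equation}
The arc $\gamma_{x,r}$ lies within $4\eps r$ of its chord, hence within $8\eps r$ of the parallel line through $x$.

\textbf{Step 2: a H\"older parametrization.} Let $\gamma$ be a short arc with chord length $\ell$. Cut it at a point equidistant from its endpoints. This point is within $\eps\ell$ of the midpoint of the chord, so the two new chords have length at most $(\frac12+\eps)\ell\le2^{-3/4}\ell$. Repeating this, we obtain at stage $k$ a partition into $2^k$ arcs of diameter at most $2\cdot2^{-3k/4}\ell$. We assign the dyadic parameters $i2^{-k}$ to their endpoints. This defines a parametrization $Y:[0,1]\to\gamma$ with $\|Y\|_{\dot C^{3/4}}\lesssim\ell$.

Thus the distribution $[\gamma]:\phi\mapsto\int_\gamma\phi\cdot dY$ is defined. So is the integral $u^\gamma(x)$ in \eqref{BS} taken over $\gamma$, for $x\notin\gamma$.

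\textbf{Step 3: the pointwise bound.} We claim that for every short arc,
\begin{equation}\label{arcbound}
|u^\gamma(x)|\lesssim1/D,\qquad D=\dist(x,\gamma).
\end{equation}
Let $y_0\in\gamma$ be a point nearest to $x$. Splitting $\gamma$ there, we may assume that $y_0$ is an endpoint. For $k\ge1$, cut $\gamma$ at the first point $y_k$ with $|y_k-y_0|=2^kD$, as long as there is one. For $k\ge0$ let $\gamma_k$ be the piece that starts at $y_k$. It has diameter at most $2^{k+2}D$.

Let $y\in\gamma_k$ with $k\ge1$. The arc from $y_0$ to $y$ is short and contains $y_k$, so $2^kD\le(1+\eps)|y-y_0|$. Also $|y-y_0|\le2|x-y|$, by the choice of $y_0$. Hence $|x-y|\ge2^{k-2}D$ on $\gamma_k$, and this is true for $k=0$ as well. On $\gamma_k$ the kernel in \eqref{BS} is therefore $O((2^kD)^{-2})$, with Lipschitz constant $O((2^kD)^{-3})$. By \eqref{young} and Step 2, $|u^{\gamma_k}(x)|\lesssim(2^kD)^{-1}$. Summing over $k$ proves \eqref{arcbound}.

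\textbf{Step 4: divergence and curl.} Let $P_k$ be the polygon inscribed in $\gamma$ at stage $k$ of Step 2. Then $[P_k]\to[\gamma]$ in distributions, and $u^{P_k}\to u^\gamma$ pointwise outside $\gamma$. The difference $u^{P_{k+1}}-u^{P_k}$ is the sum of the velocities of $2^k$ triangular loops of diameter at most $h=C2^{-3k/4}\ell$.

The velocity of such a loop is at most $C/r$ at distance $r$ from it, and at most $Ch^2/r^3$ when $r\ge h$. Its norm in $L^{6/5}(\R^3)$ is thus $O(h^{3/2})$, and
\[
\|u^{P_{k+1}}-u^{P_k}\|_{L^{6/5}}\lesssim2^{-k/8}\ell^{3/2}.
\]
By Step 1 and Lemma \ref{weight}, $\Gamma$ is a null set. Hence $u^{P_k}\to u^\gamma$ in $L^1_{loc}$, and $u^\gamma=\curl(-\Delta)^{-1}[\gamma]$ in distributions. If $\gamma$ runs from $p$ to $q$, it follows that
\begin{equation}\label{curl}
\dv u^\gamma=0,\qquad\curl u^\gamma=[\gamma]+\nabla(-\Delta)^{-1}(\delta_p-\delta_q).
\end{equation}

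\textbf{Step 5: conclusion.} Let $X$ be closed. We sum \eqref{curl} over $N$ short arcs. The endpoint terms cancel, so $u^X$ is divergence free and \eqref{vort} holds. Given $x\notin\Gamma$, let $y_0\in\Gamma$ be a nearest point. By \eqref{onearc}, every $y\in\Gamma\setminus\gamma_{y_0,R/4}$ satisfies $|x-y|\ge\frac12|y-y_0|\ge R/8$. This part of $\Gamma$ consists of at most $N+1$ short arcs. By \eqref{arcbound},
\[
|u^X(x)|\lesssim\frac1{\dist(x,\Gamma)}+\frac NR.
\]
This proves \textbf{1)} with $R'=R/(4N)$.

Let $X$ be infinite and $R=\infty$. All the arcs $\gamma^n=X([-n,n])$ are short. By \eqref{arcbound}, $|u^{\gamma^n}|\lesssim1/\dist(\cdot,\Gamma)$. The same estimate, applied to the two arcs of $\gamma^m\setminus\gamma^n$ for $m>n$, shows that $u^{\gamma^n}$ converges pointwise outside $\Gamma$. The limit defines $u^X$. By Lemma \ref{weight} and dominated convergence, the convergence also holds in $L^1_{loc}$. The endpoint terms in \eqref{curl} tend to zero locally uniformly, since $|X(\pm n)|\to\infty$. This proves \textbf{2)} and \eqref{vort}.
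\end{proof}

\end{document}
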